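\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\f}{{\sf f}}
\newcommand{\g}{{\sf g}}
\newcommand{\GQ}{{\sf G}_Q}
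\newcommand{\zero}{\mathrm{O}}
\newcommand{\uca}{\overline{\mc{C}}}
\newcommand{\lrcoef}{c_{\mu,\nu}^{\lambda}}

\begin{document}
\title{Tensor Product Multiplicities for All Acyclic Valued Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To an acyclic valued quiver $Q$ we attach an explicit cone, cut out by subfunctors on the preprojective presentations of $Q$.
We prove that the lattice points in its slices count the tensor multiplicities of the corresponding symmetrizable Kac--Moody algebra.
In Dynkin type this is Fei's cone, and we prove his conjecture on the non-simply-laced groups.
We also show that in Dynkin type a nonempty slice satisfying the root lattice condition acquires a lattice point after dilation by at most $6$.
This lowers the saturation factors of $E_7$ and $E_8$ from $144$ and $3600$ to $12$ and $60$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
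\tableofcontents

\section*{Introduction}

Let $\lrcoef$ be the multiplicity of the irreducible module $L(\lambda)$ in $L(\mu)\otimes L(\nu)$.
A {\em polyhedral model} exhibits this number as the number of lattice points in a convex polytope.
In type $A$ the hives of Knutson and Tao \cite{KT} form such a model, and they led to the saturation theorem.
For semisimple Lie algebras there are the $\mathbf{i}$-trail models of Berenstein and Zelevinsky \cite{BZ}.
For symmetrizable Kac--Moody algebras there is Littelmann's path rule \cite{Li}, which in general gives a union of polytopes.

Fei \cite{F1} built a model from the category $C^2Q$ of projective presentations of a valued Dynkin quiver $Q$.
The Auslander--Reiten theory of $C^2Q$ gives an ice quiver $\Delta_Q^2$, and the subrepresentations of $3|Q_0|$ modules give a cone.
For {\em trivially valued} $Q$, his main theorem \cite[Theorem 8.1]{F1} identifies the ring of functions on the configuration space $\Conf_{2,1}$ with the upper cluster algebra of $\Delta_Q^2$.
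It also indexes a basis by the lattice points of the cone, so that the slices of the cone count the $\lrcoef$.
He conjectured that the identification and the count remain true for all valued Dynkin quivers \cite[Conjecture 8.2]{F1}.

We show that the count needs neither the hypothesis on the valuation nor the Dynkin hypothesis.
For any connected acyclic valued quiver we define a cone $\GQ$ on the preprojective and neutral presentations (Definition \ref{D:cone}).
Its inequalities are partial sums along $\tau$-orbits, and the dimension vectors of the subfunctors of $2|Q_0|$ functors.
Every indecomposable symmetrizable Cartan matrix comes from such a quiver.
The main result of Part \ref{P:I} is the following.

\begin{theorem}[Theorem \ref{T:model}] \label{T:intro1}
Let $Q$ be any connected acyclic valued quiver, and let $\mf{g}$ be its Kac--Moody algebra.
For dominant integral weights $\mu,\nu,\lambda$, the slice $\GQ(\mu,\nu,\lambda)$ is a rational convex polytope with exactly $\lrcoef$ lattice points.
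\end{theorem}

In Part \ref{P:II} the quiver is of Dynkin type, and $G$ is the simply connected group of $\mf{g}$.
Then $\GQ$ is the cone of \cite{F1}, and we recover the algebraic statement as well.

\begin{theorem}[Theorem \ref{T:cluster}] \label{T:intro2}
For every valued Dynkin quiver, $\mb{C}[\Conf_{2,1}]$ is the graded upper cluster algebra of $\Delta_Q^2$.
It has a homogeneous basis whose leading exponents in the initial cluster run once through the lattice points of $\GQ$.
In particular, \cite[Conjecture 8.2]{F1} holds.
\end{theorem}

We then ask how far a nonempty slice can be from containing a lattice point.
Write the highest root of the dual root system as $\sum_i {\sf n}_i\alpha_i^\vee$.

\begin{theorem}[Theorem \ref{T:sat}] \label{T:intro3}
Let $Q$ be of Dynkin type, and suppose that $\mu+\nu-\lambda$ lies in the root lattice.
If $\GQ(\mu,\nu,\lambda)$ is nonempty, then $c_{d\mu,d\nu}^{d\lambda}\neq 0$ for some $d\in\{1,{\sf n}_1,{\sf n}_2,\dots\}$.
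Hence $k_G=\operatorname{lcm}({\sf n}_i)$ is a saturation factor for $G$.
\end{theorem}

The general saturation factor of Kapovich and Millson \cite{KM1} is $k_G^2$.
For $E_7$ and $E_8$ we know of no earlier improvement on their values $144$ and $3600$.
Theorem \ref{T:intro3} gives $12$ and $60$, and for an individual triple it gives $d\leq 4$ and $d\leq 6$.
The same proof covers the theorem of Knutson and Tao, and the factor $2$ in types $B$ and $C$ (see \cite{BK,S,HS}).
The factor is conjectured to be $1$ in all simply-laced types \cite{KM2}.
This was recently proved in type $D$ \cite{O}; we do not prove it in type $E$.

Here are the ideas.
The almost split pairs of $C^2Q$ give coordinates in which a crystal operator adds a single mesh.
The minimum of a linear form over the subfunctors of a functor changes in a very simple way when a mesh is added (Lemma \ref{L:mesh}).
This identifies the lattice points of $\GQ$ with string data, and no potential or cluster character is needed.
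For Theorem \ref{T:intro3} we find a closed polygon in the cone over the spherical building of $G$, taken over the function field of generic flags.
Composing PRV intertwiners around the polygon gives a matrix with a nonzero {\em rational} eigenvalue, and this eigenvalue is the required invariant.

\subsection{The Models}
Explicit inequalities for string data go back to \cite{BZ,NZ}.
In Kac--Moody type, Nakashima and Zelevinsky \cite{NZ} and Nakashima \cite{N} generate inequalities recursively, under positivity and ampleness assumptions.
For adapted sequences, combinatorial descriptions are known in the classical types \cite{KN} and in several classical affine types \cite{Kan}.
Recently Fei \cite{F4} obtained a polyhedral model in affine type $A$ from Laurent phenomenon algebras, with cones truncated by height.
Theorem \ref{T:intro1} treats all symmetrizable types at once and has no auxiliary assumption.
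Outside Dynkin type our slices are also truncated by height.

\subsection{Relation to the work of Fei, Francone and Kapovich--Leeb--Millson}
The functors defining $\GQ$ are those of \cite{F1}.
Formulas for crystal functions in terms of Auslander--Reiten quivers originate with Reineke \cite{Re}.
For skew-symmetric cluster algebras, subrepresentations are related to string cones in \cite{LS} and to crystals in \cite{F2}.
Our Lemma \ref{L:mesh} can be seen as a tropical form of \cite[Lemma 5.2]{DWZ}.

Francone \cite{Fr} proved that $\mb{C}[\Conf_{2,1}]$ is an upper cluster algebra for every simply connected semisimple $G$.
He does not obtain a cone, and he leaves the general comparison with $\Delta_Q^2$ open.
The inclusion of the upper cluster algebra of $\Delta_Q^2$ in $\mb{C}[\Conf_{2,1}]$ is already in \cite{F1}.
So the substance of Theorem \ref{T:intro2} is the cone and the count.
Generic bases for a large class of skew-symmetrizable cluster algebras, with inverted frozen variables, are constructed in \cite{F3}.
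We use instead the dual canonical basis and the string valuation of Kaveh \cite{Kav}; compare \cite{FO}.

Kapovich, Leeb and Millson \cite{KLM1,KLM2} introduced the method of finding polygons as fixed points of non-expanding maps of buildings.
They showed that alcove vertices give the factor $k_G$ for Hecke rings.
The second factor $k_G$ in \cite{KM1} comes from the passage to representations.
We follow their fixed point method, and our new step is the passage to representations in Section \ref{ss:eigen}.

\subsection*{Outline of the Paper}
In Section \ref{S:pres} we recall presentations and introduce the mesh coordinates.
In Section \ref{S:cone} we define the cone and prove Lemma \ref{L:mesh}.
Theorems \ref{T:intro1}, \ref{T:intro2} and \ref{T:intro3} are proved in Sections \ref{S:crystal}, \ref{S:cluster} and \ref{S:sat} respectively.
In Section \ref{S:epi} we say what remains open.

\subsection*{Notations and Conventions}
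Modules over algebras are finite-dimensional right modules, and $nM$ is the direct sum of $n$ copies of $M$.
Lie algebras and groups are over $\mb{C}$.
For a weight $\lambda$ we write $\lambda_i=\lambda(\alpha_i^\vee)$, except in Section \ref{S:sat}, where subscripts index tensor factors.
For a set $X$, the group of finitely supported integer vectors is $\mb{Z}^{(X)}$.

\part{The Polyhedral Model} \label{P:I}

\section{Presentations of Valued Quivers} \label{S:pres}

\subsection{Valued Quivers}
Let $Q$ be a connected acyclic valued quiver with vertices $1,\dots,n$.
Let $\Gamma$ be its species over a finite field $\mb{F}$, as in \cite[Section 1.1]{F1}.
This is a finite-dimensional hereditary algebra.
In Part \ref{P:I}, dimensions and duals are taken over $\mb{F}$.
Let $P_i$ and $S_i$ be the indecomposable projective and the simple modules, numbered so that $\Hom(P_i,P_j)=0$ for $i>j$.
Put $D_i=\End(P_i)\cong\End(S_i)$ and $d_i=\dim D_i$.
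The Cartan matrix is given by $c_{ii}=2$ and
$$c_{ij}=-\big(\dim\Ext^1(S_i,S_j)+\dim\Ext^1(S_j,S_i)\big)/d_i\qquad (i\neq j).$$
Let $\mf{g}$ be the Kac--Moody algebra with $\alpha_j(\alpha_i^\vee)=c_{ij}$.
With this convention the dimension vectors of indecomposable modules are roots of $\mf{g}$ in Dynkin type, as in \cite[Section 6.3]{F1}.

\subsection{Preprojective Presentations} \label{ss:prep}
An object of $C^2Q$ is a map $f:P_+(f)\to P_-(f)$ of projective modules, and a morphism is a commutative square $\varphi=(\varphi_+,\varphi_-)$.
Let $\f_\pm(i)$ be the multiplicity of $P_i$ in $P_\pm(f)$.
The {\em negative}, {\em positive} and {\em neutral} presentations are
$$\zero_i^-=(0\to P_i),\qquad \zero_i^+=(P_i\to 0),\qquad \Id_i=(P_i\xrightarrow{\ 1\ }P_i).$$
Each has endomorphism ring $D_i$. Directly from the definitions,
\begin{equation} \label{eq:hom}
\begin{aligned}
\Hom(\zero_i^-,f)&=\Hom(P_i,P_-(f)), & \Hom(f,\Id_i)&=\Hom(P_-(f),P_i),\\
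\Hom(\Id_i,f)&=\Hom(P_i,P_+(f)), & \Hom(f,\zero_i^+)&=\Hom(P_+(f),P_i).
\end{aligned}
\end{equation}

The category $C^2Q$ has almost split pairs, and they split in each of the two degrees \cite{B}.
Let $\tau$ be its translation.
Let $J$ be the set of pairs $k=(i,t)$ with $t\geq 0$ for which $f_k:=\tau^{-t}\zero_i^-$ is defined.
We call $i_k:=i$ the {\em colour} of $k$, and write $k^\pm=(i,t\pm1)$.
We order $J$ first by $t$ and then by $i$.
Let $K=\{k\in J\mid k^+\in J\}$.

We recall the following from \cite{DR} and \cite[Sections 2.2 and 3.2]{F1}.
The $f_k$ with $k\in K$ are the minimal presentations of the indecomposable preprojective modules.
If $Q$ is not of Dynkin type, then $K=J$ consists of all pairs $(i,t)$.
If $Q$ is of Dynkin type, then $J\setminus K$ indexes the positive presentations, and $(i_k)_{k\in K}$ is a reduced word for the longest element $w_0$.
For $k\in K$, each colour adjacent to $i_k$ occurs exactly once strictly between $k$ and $k^+$.
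The almost split pair starting at $f_k$ is
\begin{equation} \label{eq:AR}
0\to f_k\to E_k\to f_{k^+}\to 0,\qquad E_k=N_k\oplus\bigoplus_{k<l<k^+}(-c_{i_l,i_k})f_l .
\end{equation}
Here $N_k=\Id_j$ if $\Coker f_k\cong S_j$, and $N_k=0$ if $\Coker f_k$ is not simple.

The {\em vertices} are the $f_k$ $(k\in J)$ and the $\Id_i$.
In Dynkin type they are all the indecomposable objects of $C^2Q$, that is, the vertices of $\Delta_Q^2$.

\subsection{Mesh Coordinates}
Let $\mb{L}$ be the free abelian group on the vertices, and let $[f]\in \mb{L}$ be the class of a direct sum $f$ of vertices.
The coordinates of $\g\in\mb{L}\otimes\mb{R}$ are written $\g(f)$, and $\g(k):=\g(f_k)$.
The {\em mesh vectors} are
$$m_k=[f_k]-[E_k]+[f_{k^+}]\qquad (k\in K).$$
The vector $m_k$ is $[f_{k^+}]$ plus a combination of earlier and neutral vertices.
So the $m_k$, $[\zero_i^-]$ and $[\Id_i]$ form a basis of $\mb{L}$, and we can write uniquely
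\begin{equation} \label{eq:coord}
\g=\sum_i(\lambda_i-\nu_i)[\zero_i^-]+\sum_i\nu_i[\Id_i]+\g_a,\qquad \g_a:=\sum_{k\in K}a_km_k.
\end{equation}
Since \eqref{eq:AR} splits in each degree, $\nu_i=\sum_f\g(f)\f_+(i)$ and $\lambda_i=\sum_f\g(f)\f_-(i)$.
We put $a_k=0$ for $k\in J\setminus K$, and set
$$\beta=\sum_k a_k\alpha_{i_k},\qquad \mu_i=\sum_{i_k=i}\g(k),\qquad \sigma_k(a)=a_k+\sum_{p>k}c_{i_k,i_p}a_p\quad(k\in J).$$

\begin{lemma} \label{L:tail}
We have $\mu_i=\lambda_i-\nu_i+\beta(\alpha_i^\vee)$ and $\sigma_k(a)=\sum_{l>k,\ i_l=i_k}\g(l)$.
\end{lemma}

\begin{proof}
The coordinates of colour $i$ in $m_p$ add up to $c_{i,i_p}$. This gives the first formula.
Now let $i=i_k$.
If $p>k$, all the nonzero ones come after $k$.
If $p<k$, none of them does, because the first index of colour $i$ after $p$ is at most $k$.
If $p=k$, only the coefficient $1$ at $k^+$ comes after $k$.
\end{proof}

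\section{The Cone $\GQ$} \label{S:cone}

\subsection{The Inequalities}
By a {\em functor} we mean a covariant $\mb{F}$-linear functor from the additive category generated by the vertices to finite-dimensional vector spaces.
For a functor $S$ we put
$$\g(S)=\sum_f\g(f)\dim S(f),\qquad a(S)=\g_a(S).$$
Consider the functors
$$T_i^+(f)=\Hom(P_+(f),S_i)^*,\qquad T_i^0(f)=\Hom(P_-(f),S_i)^*.$$
They take each pair \eqref{eq:AR} to a short exact sequence, so $a(T_i^+)=a(T_i^0)=0$.

\begin{definition} \label{D:cone}
The cone $\GQ\subset\mb{L}\otimes\mb{R}$ is defined by
\begin{align}
\textstyle\sum_{s\leq t}\g(i,s)&\geq 0 &&\text{for all $(i,t)\in J$,} \label{eq:U}\\
\g(S)&\geq 0 &&\text{for all $i$ and all subfunctors $S\subseteq T_i^0$,} \label{eq:L}\\
\g(S)&\geq 0 &&\text{for all $i$ and all subfunctors $S\subseteq T_i^+$.} \label{eq:R}
\end{align}
For dominant integral $\mu,\nu,\lambda$, the slice $\GQ(\mu,\nu,\lambda)$ consists of the $\g\in\GQ$ whose coordinates \eqref{eq:coord} are the given $\nu_i$ and $\lambda_i$, and for which $\beta=\mu+\nu-\lambda$.
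If $Q$ is not of Dynkin type, we also require that $a_{(i,t)}=0$ whenever $t$ is at least the height of $\beta$.
\end{definition}

By Lemma \ref{L:tail}, the numbers $\mu_i$ attached to a point of the slice are those of the given $\mu$.

\begin{lemma} \label{L:T}
\begin{enumerate}
\item A proper subfunctor of $T_i^+$ vanishes on all negative and neutral presentations.
\item A proper nonzero subfunctor of $T_i^0$ vanishes on all negative presentations and agrees with $T_i^0$ on the neutral ones.
\item There is a subfunctor $T_i'\subset T_i^0$ which vanishes at $\zero_i^-$ and agrees with $T_i^0$ at every other vertex.
\item The functor $T_i^0$ has a nonzero subfunctor supported at $\Id_i$. In Dynkin type, $T_i^+$ has one supported at $\zero_i^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\Hom(P,S_i)^*$ is the component of $P/\rad P$ at $i$.
Any nonzero element of it is the image of the generator of $P_i$ under a split monomorphism $P_i\to P$, and a retraction sends it back to that generator.
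By \eqref{eq:hom}, it follows that $T_i^+$ is generated by its value at $\Id_i$, and $T_i^0$ by its value at $\zero_i^-$.
It also follows that every nonzero element of $T_i^0(f)$ has a nonzero image in $T_i^0(\Id_i)$ under some morphism.
In Dynkin type the same holds for $T_i^+$ and $\zero_i^+$.
These four values are one-dimensional over $D_i$, and the two functors vanish on the remaining negative and neutral presentations.
This proves (1) and (2).

Let $f$ be a vertex, and suppose that $\varphi:f\to\zero_i^-$ has $T_i^0(\varphi)\neq0$.
Precomposing with a suitable map $\zero_i^-\to f$ gives a nonzero, hence invertible, endomorphism of $\zero_i^-$.
So $f=\zero_i^-$, which proves (3).
The dual argument proves (4).
\end{proof}

In view of \eqref{eq:coord}, we get
\begin{equation} \label{eq:values}
\begin{aligned}
\g(T_i^+)&=d_i\nu_i, & \g(S)&=a(S) &&\text{for $S\subsetneq T_i^+$},\\
\g(T_i^0)&=d_i\lambda_i, & \g(S)&=d_i\nu_i+a(S) &&\text{for $0\neq S\subsetneq T_i^0$}.
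\end{aligned}
\end{equation}

\begin{remark} \label{r:compare}
In Dynkin type, $T_i^+$ and $T_i^0$ are the modules $T_{\zero_i^+}$ and $T_{\Id_i}$ of \cite[Section 5.2]{F1}, and \eqref{eq:U} lists the subrepresentations of $T_{\zero_i^-}$.
For valued quivers that paper defines the first two by their maps on tops and their dimension vectors $\f_\pm(i)$.
These vectors are $\dim T_i^+/d_i$ and $\dim T_i^0/d_i$, and we measure subrepresentations in the same units.
Only proper subrepresentations are listed in \cite{F1}.
This makes no difference: each of the modules has a simple top at a vertex whose coordinate is nonnegative by one of the listed inequalities.
Thus $\GQ$ is the cone ${\sf G}_{\Delta_Q^2}$.
\end{remark}

For a finitely supported real vector $a=(a_k)_{k\in K}$, define
$$r_i^+(a)=-\frac{1}{d_i}\min_{S\subseteq T_i^+}a(S),\qquad r_i^0(a)=-\frac{1}{d_i}\min_{S\subseteq T_i^0}a(S).$$
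The minima are over finite sets of numbers, and both functions are nonnegative.

\begin{lemma} \label{L:positive}
If $r_i^+(a)=0$ for all $i$, then $a_k\geq0$ for all $k$.
\end{lemma}

\begin{proof}
Let $H=\Hom(f_{k^+},-)$.
Since the pairs \eqref{eq:AR} are almost split, $m_p(H)=0$ for $p\neq k$, and $m_k(H)>0$.
So it suffices to show that $a(H)\geq0$.

The map $\varphi\mapsto\varphi_+$ embeds $H$ in $H'=\Hom(P_+(f_{k^+}),P_+(-))$.
Indeed, if $\varphi_+=0$, then $\varphi_-$ factors through $\Coker f_{k^+}$.
This module is zero or indecomposable non-projective, so it has no nonzero map to a projective module over the hereditary algebra $\Gamma$.

Now $H'=P_+(-)\otimes_\Gamma Y$ for the left module $Y=\Hom(P_+(f_{k^+}),\Gamma)$.
A composition series of $Y$ filters $H'$ with factors $P_+(-)\otimes_\Gamma S_i^*\cong T_i^+$.
Hence $H$ is filtered by subfunctors of the $T_i^+$, and $a(H)\geq 0$.
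\end{proof}

\subsection{Adding a Mesh}
We call $k\in J$ {\em active} for $a$ if it is the first index of its colour at which $\sigma_\bullet(a)$ attains its maximum on that colour.
Let $\epsilon_k$ be the unit vector at $k$.

\begin{lemma} \label{L:mesh}
Let $a\in\mb{Z}^{(K)}$, let $k\in K$ be active for $a$, and put $a'=a+\epsilon_k$.
Then $r_i^+(a')=r_i^+(a)$ for all $i$, and
$$r_i^0(a')=\begin{cases} \max\big(r_i^0(a),\ \g_{a'}(k)\big) & \text{if $k=(i,0)$,}\\ r_i^0(a) & \text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
Let $T$ be $T_i^+$ or $T_i^0$, and let $S\subseteq T$.
Define $S^\flat\subseteq S$ by replacing $S(f_{k^+})$ with the image of $S(E_k)$.
Define $S^\sharp\supseteq S$ by replacing $S(f_k)$ with the preimage of $S(E_k)$ in $T(f_k)$.
All other values are unchanged, including the value at $E_k$.

Any morphism from $f_k$ to a different vertex factors through $E_k$, and any endomorphism of $f_k$ extends to $E_k$.
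Hence $S^\sharp$ is a subfunctor. Dually, so is $S^\flat$.
Since $T$ is exact on \eqref{eq:AR},
\begin{equation} \label{eq:closed}
S=S^\flat=S^\sharp\quad\Longrightarrow\quad m_k(S)=0,\ \text{ that is, }\ a'(S)=a(S).
\end{equation}

By Lemma \ref{L:tail}, $\g_a(k^+)=\sigma_k(a)-\sigma_{k^+}(a)\geq 0$, and $\g_{a'}(k^+)=\g_a(k^+)+1$.
So passing from $S$ to $S^\flat$ increases neither $a(S)$ nor $a'(S)$.
We may therefore take both minima over the subfunctors with $S=S^\flat$.

Suppose that $k$ is not the first index of its colour.
Then $\g_a(k)=\sigma_{k^-}(a)-\sigma_k(a)\leq-1$, so $\g_{a'}(k)\leq0$.
Passing to $S^\sharp$ again increases neither form, and it preserves the condition $S=S^\flat$.
By \eqref{eq:closed} the two minima agree.

Suppose that $k$ is the first index of its colour, so that $f_k$ is negative.
If $T(f_k)=0$, then always $S=S^\sharp$, and the minima agree.
The only other case is $T=T_i^0$ and $k=(i,0)$.
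If $S\neq S^\sharp$, then $S^\sharp(f_k)\neq0$, so $S^\sharp=T$ and $S=T_i'$ by Lemma \ref{L:T}.
Thus $a$ and $a'$ agree on every $S=S^\flat$ other than $T_i'$.
Since $a(T)=a'(T)=0$, we have
$$a'(T_i')=-d_i\g_{a'}(k)<-d_i\g_a(k)=a(T_i').$$
The formula follows.
\end{proof}

\section{Comparison with the Crystal} \label{S:crystal}

\subsection{Review of String Data}
Let $B(\infty)$ be Kashiwara's crystal of $\mf{g}$, with its ordinary and its starred operators.
The {\em string datum} $a(b)=(a_k)_{k\in K}$ of $b$ is defined by running through $K$ in increasing order.
At step $k$ we record $a_k=\varepsilon_{i_k}(b)$ and replace $b$ by $\tilde e_{i_k}^{a_k}b$.
We have $\wt b=-\beta$, where $\beta=\sum_k a_k\alpha_{i_k}$. We need three known facts.

\begin{enumerate}
\item[(C1)] The map $b\mapsto a(b)\in\mb{Z}^{(K)}$ is injective, and
$$\varepsilon_j^*(b)=\max\{\sigma_k(a(b))\mid k\in J,\ i_k=j\}.$$
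The active index $k$ of colour $j$ lies in $K$, and $a(\tilde f_j^*b)=a(b)+\epsilon_k$.
\item[(C2)] Put $\kappa_i(b)=\beta(\alpha_i^\vee)-\varepsilon_i^*(b)$. Then $\varepsilon_i(\tilde f_j^*b)=\varepsilon_i(b)$ for $j\neq i$, and
$$\varepsilon_i(\tilde f_i^*b)=\max\big(\varepsilon_i(b),\kappa_i(\tilde f_i^*b)\big).$$
\item[(C3)] The multiplicity $\lrcoef$ is the number of $b$ of weight $\lambda-\mu-\nu$ such that $\varepsilon_i^*(b)\leq\mu_i$ and $\varepsilon_i(b)\leq\nu_i$ for all $i$.
\end{enumerate}

Fact (C1) is the Kashiwara embedding \cite[Theorem 2.2.1]{K1}, in the form of \cite[Section 2]{NZ}, composed with $*$.
In Dynkin type one extends the reduced word to an infinite sequence, and all the extra coordinates vanish.
One step of the same embedding gives (C2).
Namely, if $b_0$ is obtained from $b$ by applying $\tilde e_j^*$ as often as possible, then $\varepsilon_i(b)=\varepsilon_i(b_0)$ for $j\neq i$, and $\varepsilon_i(b)=\max(\varepsilon_i(b_0),\kappa_i(b))$ for $j=i$.
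Moreover $\kappa_i(\tilde f_i^*b)=\kappa_i(b)+1$.
Fact (C3) is the tensor product rule together with the description of $B(\mu)$ inside $B(\infty)$; see \cite{K3}.

\subsection{The Lattice Points}

\begin{proposition} \label{P:string}
A vector $a\in\mb{Z}^{(K)}$ is a string datum if and only if $r_i^+(a)=0$ for all $i$.
For every $b\in B(\infty)$ we have $\varepsilon_i(b)=r_i^0(a(b))$.
\end{proposition}

\begin{proof}
Every $b$ is obtained from the highest element by the operators $\tilde f_j^*$.
So $r_i^+(a(b))=0$ by (C1) and Lemma \ref{L:mesh}.

Conversely, suppose that $r_i^+(a)=0$ for all $i$.
Then $a\geq0$ by Lemma \ref{L:positive}, and we use induction on $\sum_k a_k$.
If $a\neq0$, its last nonzero coordinate $a_p$ gives $\sigma_p(a)=a_p>0$.
Let $k$ be the last index of colour $i_p$ at which $\sigma_\bullet(a)$ is maximal on that colour.
It exists and lies in $K$, because $\sigma_l(a)=0$ for $l$ large and for $l\notin K$.
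On this colour, subtracting $\epsilon_k$ lowers $\sigma_l$ by $2$, $1$ or $0$ according as $l<k$, $l=k$ or $l>k$.
Hence $k$ is active for $a-\epsilon_k$.
By Lemma \ref{L:mesh} and induction, $a-\epsilon_k$ is a string datum. By (C1), so is $a$.

The last assertion is clear for the highest element.
Assume it for $b$, and let $b'=\tilde f_j^*b$, $a=a(b)$ and $a'=a(b')=a+\epsilon_k$.
If $j\neq i$, neither side changes. Let $j=i$.
By Lemma \ref{L:tail} and (C1),
$$\g_a(i,0)=\beta(\alpha_i^\vee)-\sigma_{(i,0)}(a)\geq\kappa_i(b),$$
with equality if $k=(i,0)$.
In that case $\g_{a'}(k)=\kappa_i(b')$, and Lemma \ref{L:mesh} is exactly the recursion (C2).
If $k\neq(i,0)$, the subfunctor $T_i'$ and the same inequality for $b'$ give
$$\varepsilon_i(b)=r_i^0(a)=r_i^0(a')\geq\g_{a'}(i,0)\geq\kappa_i(b').$$
So $\varepsilon_i(b')=\varepsilon_i(b)=r_i^0(a')$ by (C2).
\end{proof}

\begin{theorem} \label{T:model}
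The slice $\GQ(\mu,\nu,\lambda)$ is a rational convex polytope.
The coordinate $a$ maps its lattice points bijectively onto the string data of the elements counted in {\rm (C3)}.
In particular it has exactly $\lrcoef$ lattice points.
\end{theorem}

\begin{proof}
Only finitely many coordinates are nonzero on the slice, so only finitely many distinct inequalities occur.
The slice is bounded, because $a\geq0$ by \eqref{eq:values} and Lemma \ref{L:positive}, while $\sum_k a_k\alpha_{i_k}$ is fixed.

A lattice point of the slice is determined by $a\in\mb{Z}^{(K)}$.
The numbers $\nu_i$ and $\lambda_i$ are nonnegative.
So by \eqref{eq:values} and Proposition \ref{P:string}, the inequalities \eqref{eq:R} say that $a=a(b)$ for some $b$.
Then \eqref{eq:L} says that $\nu_i\geq r_i^0(a)=\varepsilon_i(b)$.
By Lemma \ref{L:tail}, \eqref{eq:U} says that $\mu_i\geq\sigma_k(a)$ for all $k$ of colour $i$, that is, $\mu_i\geq\varepsilon_i^*(b)$.

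Outside Dynkin type the truncation loses no string datum.
Each passage through the colours $1,\dots,n$ lowers the height of $\beta$ by at least one, until the highest element is reached.
\end{proof}

\begin{example}[$G_2$]
Take $d=(3,1)$, and number $J$ as $1,\dots,8$.
The dimensions of $T_2^0$ on $f_1,\dots,f_8$ are $0,1,3,2,3,1,0,0$.
Its subfunctors include the five which agree with $T_2^0$ on $\Id_2$ and on the $f_l$ with $l\geq l_0$, for $l_0=7,6,5,4,3$, and vanish elsewhere.
In mesh coordinates they give
$$\nu_2\ \geq\ a_6,\quad 3a_5-a_4,\quad 2a_4-3a_3,\quad 3a_3-2a_2,\quad a_2-3a_1.$$
\end{example}

\part{The Dynkin Case} \label{P:II}

\section{Cluster Structure on $\mb{C}[\Conf_{2,1}]$} \label{S:cluster}

\subsection{The Ring and the Seed} \label{ss:seed}
From now on $Q$ is of Dynkin type.
Let $H$ be a maximal torus of $G$, let $U^\pm$ be opposite maximal unipotent subgroups normalized by it, and put $U=U^+$.
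Let $\mc{A}=U^-\backslash G$.
The Chevalley generators $e_{\pm i}$ act on $\mb{C}[\mc{A}]=\bigoplus_\mu L(\mu)$ by locally nilpotent derivations.
The ring $\mc{R}=\mb{C}[\Conf_{2,1}]$ consists of the $G$-invariant functions on $\mc{A}\times\mc{A}\times G/U$.
It is factorial \cite[Section 7.1]{F1}.

Restrict functions to the triples $(A,U^-h,U)$, and put $z_i=h^{\varpi_i}$.
By \cite{PRV} this identifies $\mc{R}$ with the graded subring of $\mb{C}[\mc{A}][z_1,\dots,z_n]$ with components
$$\mc{R}_{\mu,\nu,\lambda}=\{v\in L(\mu)_{\lambda-\nu}\mid e_i^{\nu_i+1}v=0\text{ for all $i$}\}\,z^\nu .$$

For $k\in J$, let $\gamma_k=\sum_j(\f_-(j)-\f_+(j))\varpi_j$, computed for $f=f_k$.
Let $w_k$ be the ordered product of the simple reflections $s_{i_p}$ with $p\in K$ and $p<k$.
Then $\gamma_k=w_k\varpi_{i_k}$.
Indeed, the two sides agree for $k=(i,0)$, and both satisfy $\gamma_k+\gamma_{k^+}=-\sum_{k<l<k^+}c_{i_l,i_k}\gamma_l$.
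Let $\Delta_k=\Delta_{\varpi_{i_k},\gamma_k}$ be the generalized minor \cite{FZ}; it spans $L(\varpi_{i_k})_{\gamma_k}$.
The initial cluster consists of
$$x_f=\Delta_k\,z^{\f_+}\quad(f=f_k),\qquad x_{\Id_i}=z_i.$$
The negative, positive and neutral vertices are frozen.
At a mutable vertex $f_k$, the exchange binomial of $\Delta_Q^2$ is
$$x^{[f_{k^+}]+[E_{k^-}]}+x^{[f_{k^-}]+[E_k]}.$$
The ratio of its two terms is $y_k=x^{m_k-m_{k^-}}$.
The upper cluster algebra $\uca(\Delta_Q^2)$ consists of the elements which, in every cluster, are Laurent in the mutable variables and polynomial in the frozen ones.

\begin{remark} \label{r:dual}
Let $\mu^*=-w_0\mu$ and $\varpi_{i^*}=\varpi_i^*$.
In \cite{F1} the variable at $f=f_k$ is a generalized minor of degree $(\varpi_{i_k}^*,\f_-,\f_+)$, whereas ours has degree $(\varpi_{i_k},\f_+,\f_-)$.
The two conventions differ by an automorphism of $\mc{R}$.
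There is an automorphism $v\mapsto v^\omega$ of $\mb{C}[\mc{A}]$, induced by a Chevalley involution, which interchanges $e_i$ and $e_{-i}$ and sends $\Delta_{\varpi_i,\gamma}$ to $\Delta_{\varpi_{i^*},-\gamma}$; see \cite[(2.25)]{FZ}.
For $v$ of weight $\lambda-\nu$, with $\lambda$ and $\nu$ dominant, we have $e_i^{\nu_i+1}v=0$ if and only if $e_{-i}^{\lambda_i+1}v=0$.
So $vz^\nu\mapsto v^\omega z^\lambda$ is an automorphism of $\mc{R}$ sending the degree $(\mu,\nu,\lambda)$ to $(\mu^*,\lambda,\nu)$.
\end{remark}

\subsection{Leading Exponents}
For $0\neq v\in\mb{C}[\mc{A}]$, apply the operators $\exp(t_ke_{i_k})$, $k\in K$, in increasing order of $k$.
The result is a polynomial in the $t_k$ with coefficients in $\mb{C}[\mc{A}]$.
Let $a(v)$ be its lexicographically largest exponent.
Since the operators are ring homomorphisms, $a(vv')=a(v)+a(v')$.

For a nonzero $s=vz^\nu\in\mc{R}_{\mu,\nu,\lambda}$, let $\lt(s)\in\mb{L}$ be the vector with coordinates $\nu$, $\lambda$ and $a(v)$ in \eqref{eq:coord}.
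Then $\lt(ss')=\lt(s)+\lt(s')$, and we extend $\lt$ to ratios of homogeneous elements.

The dual canonical basis $\{v_b\}$ of $L(\mu)$ is indexed by the $b\in B(\infty)$ with $\varepsilon_i^*(b)\leq\mu_i$ for all $i$, and $v_b$ has weight $\mu+\wt b$.
We use two of its properties \cite[Section 5]{K2}.
The kernel of $e_i^{m+1}$ is spanned by the $v_b$ with $\varepsilon_i(b)\leq m$.
If $m=\varepsilon_i(b)$, then $e_i^mv_b$ is a nonzero multiple of $v_{\tilde e_i^mb}$.
It follows that $a(v_b)=a(b)$, and that the $v_bz^\nu$ with $\varepsilon_i(b)\leq\nu_i$ for all $i$ form a basis of $\mc{R}$.

\begin{lemma} \label{L:lt}
\begin{enumerate}
\item The map $\lt$ is a bijection from this basis onto $\GQ\cap\mb{L}$, and it sends every nonzero homogeneous element of $\mc{R}$ into $\GQ$.
\item Each $x_f$ lies in $\mc{R}$, and $\lt(x_f)=[f]$.
\item The $x_f$ are algebraically independent. For a nonzero homogeneous Laurent polynomial $s$ in them, $\lt(s)$ is the exponent of $s$ with lexicographically largest coordinate $a$.
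\end{enumerate}
\end{lemma}

\begin{proof}
On $\GQ$ the numbers $\mu_i,\nu_i,\lambda_i$ are nonnegative.
So the bijection in (1) is Theorem \ref{T:model}.
Distinct basis elements of one degree have distinct $a$, so their leading terms cannot cancel.
This proves the rest of (1).

The inequalities of $\GQ$ have nonnegative coefficients, so $[f]\in\GQ$.
By (1) there is a basis element $s$ with $\lt(s)=[f]$.
For $f=f_k$ it lies in $L(\varpi_{i_k})_{\gamma_k}z^{\f_+}=\mb{C}x_f$, and for $f=\Id_i$ it lies in $\mb{C}z_i$.
This proves (2).

Hence $\lt(x^\g)=\g$.
Distinct exponents of the same degree have distinct coordinates $a$, and (3) follows.
\end{proof}

The coordinate $a$ of the exponent of $y_k$ is $\epsilon_k-\epsilon_{k^-}$, which is lexicographically negative.
So if $s=x^\g F(y)$ for a polynomial $F$ with $F(0)\neq0$, then $\lt(s)=\g$.
Thus the leading exponent extends the $\g$-vector.

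\subsection{The Upper Cluster Algebra}

\begin{theorem} \label{T:cluster}
For every valued Dynkin quiver, $\mc{R}=\uca(\Delta_Q^2)$ as graded algebras.
The leading exponent maps the basis $\{v_bz^\nu\}$ bijectively onto the lattice points of $\GQ$.
In particular, \cite[Conjecture 8.2]{F1} holds.
\end{theorem}

\begin{proof}
We first invert the frozen variables.
Since the $e_i$ are locally nilpotent, inverting the $z_i$ in $\mc{R}$ gives $\mb{C}[\mc{A}][z^{\pm1}]$.
The other frozen variables are, up to powers of $z$, the minors $\Delta_{\varpi_i,\varpi_i}$ and $\Delta_{\varpi_i,w_0\varpi_i}$.
Their nonvanishing locus in $\mc{A}$ is the double Bruhat cell $G^{e,w_0}$.
So the localization of $\mc{R}$ at all the frozen variables is $\mc{R}^\circ=\mb{C}[G^{e,w_0}][z^{\pm1}]$.

We apply \cite[Theorem 2.10]{BFZ} to the reverse of the reduced word $(i_k)_{k\in K}$.
It says that $\mb{C}[G^{e,w_0}]$ is the upper cluster algebra, with inverted frozen variables, of the seed obtained from ours by setting $z=1$.
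Our exchange binomials are homogeneous in $z$, and this property is preserved by mutation.
So each of our cluster variables is a Laurent monomial in $z$ times the corresponding variable of \cite{BFZ}.
Therefore $\mc{R}^\circ$ is the intersection of the Laurent polynomial rings of all our clusters.

Let $u$ be a frozen vertex.
The order of a Laurent expansion in $x_u$ does not depend on the cluster, because $x_u$ divides no exchange binomial.
Hence $\uca(\Delta_Q^2)$ consists of the elements of $\mc{R}^\circ$ whose initial Laurent expansion is polynomial in the frozen variables.
We claim that
\begin{equation} \label{eq:nodiv}
\text{$x_u\mc{R}$ contains no nonzero polynomial in the variables $x_f$, $f\neq u$.}
\end{equation}
If it contained one, it would contain a homogeneous one, say $P$.
By Lemma \ref{L:lt}, $\lt(P/x_u)$ would be a point of $\GQ$ with coordinate $-1$ at $u$.
But $\g(u)\geq0$ on $\GQ$, by \eqref{eq:U} and Lemma \ref{L:T}(4).
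This proves \eqref{eq:nodiv}.

Suppose that $s\in\mc{R}$ has negative order $-m$ in $x_u$.
Then $x_u^mMs=P$ for a monomial $M$ in the other variables and a polynomial $P$ with $P|_{x_u=0}\neq0$.
So $P|_{x_u=0}\in x_u\mc{R}$, contrary to \eqref{eq:nodiv}.
Hence $\mc{R}\subseteq\uca(\Delta_Q^2)$.

For the converse, grade $\mc{R}$ by $\sum_i(\mu_i+\nu_i+\lambda_i)$.
The components of degree $0$ and $1$ are $\mb{C}$ and $0$, and each frozen variable has degree $2$.
So the frozen variables are irreducible, hence prime.
Let $s\in\uca(\Delta_Q^2)$.
Then $Ms\in\mc{R}$ for a monomial $M$ in the mutable variables, and $M's\in\mc{R}$ for a monomial $M'$ in the frozen ones.
By \eqref{eq:nodiv}, $M$ and $M'$ are coprime in the factorial ring $\mc{R}$. So $s\in\mc{R}$.

The statement on the basis is Lemma \ref{L:lt}.
The conjecture follows from this and Theorem \ref{T:model}, through Remarks \ref{r:compare} and \ref{r:dual}.
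\end{proof}

\section{Lattice Points after Dilation} \label{S:sat}

We treat any number of tensor factors.
Let $\Lambda\supseteq\Lambda_r$ be the weight and root lattices, and give $\mb{E}=\Lambda\otimes\mb{R}$ a $W$-invariant inner product.

\begin{theorem} \label{T:sat}
Let $\lambda_1,\dots,\lambda_\ell$ be dominant integral weights with sum in $\Lambda_r$.
Suppose that $\big(\bigotimes_jL(N\lambda_j)\big)^G\neq0$ for some $N\geq1$.
Then $\big(\bigotimes_jL(d\lambda_j)\big)^G\neq0$ for some $d\in\{1,{\sf n}_1,\dots,{\sf n}_n\}$.
\end{theorem}

This implies Theorem \ref{T:intro3}.
A nonempty slice has a rational point, so by Theorem \ref{T:model} the hypothesis holds for $(\mu,\nu,\lambda^*)$.
The degrees of nonzero invariants form a semigroup, so $d$ may be replaced by its multiple $k_G$.
We keep the hypotheses of Theorem \ref{T:sat} for the rest of the section.

\subsection{The Vector Building}
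Let $\mb{K}$ be the fraction field of $\mc{O}=\mb{C}[G^\ell]$, and let $(g_1,\dots,g_\ell)\in G(\mb{K})^\ell$ be the generic point.
Let $\mc{B}$ be the Euclidean cone over the spherical building of $G(\mb{K})$.
It is a complete CAT(0) space \cite[II.3.14 and II.10A]{BH}.

We identify the standard apartment with $\mb{E}$.
Then $\mc{B}$ is the union of the apartments $g\mb{E}$ for $g\in G(\mb{K})$, and any two closed Weyl chambers lie in a common apartment.
The stabilizer of $\chi\in\mb{E}$ is the parabolic subgroup with roots $\{\alpha\mid(\alpha,\chi)\geq0\}$.
The orbit $W\chi$ depends only on the point $g\chi$.
We write $|p|$ for the distance from $p$ to the origin.

For two points $p=g\chi$ and $\zeta=g\chi'$, put
$$p+\zeta=g(\chi+\chi'),\qquad (p,\zeta)=(\chi,\chi').$$
The point $p+\zeta$ is twice the midpoint of $p$ and $\zeta$, and $(p,\zeta)$ is determined by the distances between $p$, $\zeta$ and the origin.
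So both are independent of the apartment.
By the CAT(0) inequality for midpoints, $p\mapsto p+\zeta$ is $1$-Lipschitz.
The function $p\mapsto(p,\zeta)$ is $|\zeta|$-Lipschitz on each closed chamber, hence on $\mc{B}$.

The affine Weyl group $W_a=W\ltimes\Lambda_r$ acts on $\mb{E}$, with walls $\chi(\alpha^\vee)\in\mb{Z}$.
Its fundamental alcove has the vertices $0$ and $\varpi_i/{\sf n}_i$.
The {\em type} of $g\chi$ is the orbit $W_a\chi$, and $g\chi$ is a {\em vertex} if $\chi$ is a vertex of an alcove.

Let $\zeta_j=g_j\lambda_j$, and define the $1$-Lipschitz map
$$\Phi(p)=\big(\cdots((p+\zeta_1)+\zeta_2)+\cdots\big)+\zeta_\ell .$$
The lattice $\Lambda$ acts on $\mb{E}/W_a$ by translation, through $\Lambda/\Lambda_r$.
Adding $\zeta_j$ changes the type by the class of $\lambda_j$.
Since $\sum_j\lambda_j\in\Lambda_r$, the map $\Phi$ preserves types.

For $\chi\in\Lambda$, let $\bar\chi$ be its dominant conjugate, and let $v_\chi\in L(\bar\chi)$ be an extremal vector of weight $\chi$.

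\begin{lemma} \label{L:ss}
We have $\sum_j(p,\zeta_j)\leq0$ for all $p\in\mc{B}$.
\end{lemma}

\begin{proof}
Let $F$ be a nonzero invariant linear form on $\bigotimes_jL(N\lambda_j)$.
The $G$-orbit of a highest weight vector spans its module, so $F(\bigotimes_jg_jv_{N\lambda_j})\neq0$ in $\mb{K}$.

Write $p=g\chi$ with $\chi$ dominant.
By the Bruhat decomposition, $g^{-1}g_j\in u_jw_jH(\mb{K})U(\mb{K})$ for some $u_j\in U(\mb{K})$ and $w_j\in W$.
Both $p$ and $\zeta_j$ lie in $gu_j\mb{E}$, and $(p,\zeta_j)=(\chi,w_j\lambda_j)$.
By invariance, $F(\bigotimes_ju_jv_{Nw_j\lambda_j})\neq0$, so this tensor has a nonzero component of weight $0$.
All its weights are obtained from $N\sum_jw_j\lambda_j$ by adding positive roots.
Hence $(\chi,\sum_jw_j\lambda_j)\leq0$.
\end{proof}

\subsection{A Fixed Vertex}
The next statement is a form of the fixed point theorem of \cite{KLM1}. We include a proof.

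\begin{proposition} \label{P:fixed}
The map $\Phi$ fixes a vertex of $\mc{B}$.
\end{proposition}

\begin{proof}
For $p\in\mc{B}$, put $p_0=p$ and $p_j=p_{j-1}+\zeta_j$.
Then
$$|p_j|^2=|p_{j-1}|^2+2(p_{j-1},\zeta_j)+|\lambda_j|^2,\qquad \dist(p_{j-1},p)\leq\sum_{l<j}|\lambda_l|.$$
By Lemma \ref{L:ss} and the Lipschitz bound, $|\Phi(p)|^2\leq|p|^2+C$, where $C=(\sum_j|\lambda_j|)^2$.

Let $0<\delta<1$.
The strict contraction $p\mapsto(1-\delta)\Phi(p)$ has a fixed point $p$.
For this point $|\Phi(p)|^2\leq(1-\delta)^2|\Phi(p)|^2+C$, so $|\Phi(p)|^2\leq C/\delta$.
Therefore
$$\dist(p,\Phi(p))=\delta|\Phi(p)|\leq\sqrt{C\delta}.$$

Write $p=g\chi$, with $\chi$ in a closed alcove $\mf{a}$.
Choose a vertex $\xi$ of $\mf{a}$ at which the barycentric coordinate of $\chi$ is at least $1/(n+1)$, and put $q=g\xi$.
The alcove $g\mf{a}$ lies in a closed chamber.
So we may change $g$, without moving $g\mf{a}$, so that $\Phi(q)=g\xi'$ with $\xi'\in\mb{E}$.
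As $\Phi$ preserves types, $\xi'\in W_a\xi$.
As $\Phi$ is $1$-Lipschitz,
\begin{equation} \label{eq:near}
|\xi'-\chi|\leq \dist(\Phi(q),\Phi(p))+\dist(\Phi(p),p)\leq|\xi-\chi|+\sqrt{C\delta}.
\end{equation}

The function $\eta\mapsto|\xi'-\eta|^2-|\xi-\eta|^2$ is affine.
It is nonnegative on $\mf{a}$, because the $W_a$-invariant folding of $\mb{E}$ onto $\mf{a}$ is $1$-Lipschitz.
Its value at $\xi$ is $|\xi'-\xi|^2$.
Evaluating it at $\chi$ and using \eqref{eq:near}, we get
$$\frac{|\xi'-\xi|^2}{n+1}\leq 2\operatorname{diam}(\mf{a})\sqrt{C\delta}+C\delta.$$
The distances between distinct vertices of $\mb{E}$ are bounded below.
So for small $\delta$ we have $\xi'=\xi$, that is, $\Phi(q)=q$.
\end{proof}

\subsection{From the Polygon to an Invariant} \label{ss:eigen}
We use Kumar's refinement of the PRV conjecture \cite[Theorem 2.10]{Ku}.
It states that for $\chi,\chi'\in\Lambda$, the submodule of $L(\bar\chi)\otimes L(\bar\chi')$ generated by $v_\chi\otimes v_{\chi'}$ contains $L(\overline{\chi+\chi'})$ exactly once.
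By complete reducibility there is a $G$-map
\begin{equation} \label{eq:PRV}
\psi:L(\bar\chi)\otimes L(\bar\chi')\to L(\overline{\chi+\chi'})\quad\text{with}\quad\psi(v_\chi\otimes v_{\chi'})=v_{\chi+\chi'}.
\end{equation}
Indeed, the projection onto that summand does not kill the generator, and an extremal weight space is one-dimensional.

Call $p=g\chi\in\mc{B}$ {\em integral} if $\chi\in\Lambda$.
For such a point put $V(p)=L(\bar\chi)$, and let $\mc{L}(p)=\mb{K}\,gv_\chi\subseteq V(p)\otimes\mb{K}$.
This line depends only on $p$, since $\chi$ and $\mb{K}v_\chi$ have the same stabilizer.

\begin{proof}[Proof of Theorem \ref{T:sat}]
Let $q$ be a vertex fixed by $\Phi$.
For some $d\in\{1,{\sf n}_1,\dots,{\sf n}_n\}$, the point $p_0=dq$ is integral.
The points $p_j=p_{j-1}+d\zeta_j$ are then integral too, and $p_\ell=d\,\Phi(q)=p_0$.

Apply \eqref{eq:PRV} in an apartment containing $p_{j-1}$ and $d\zeta_j$.
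We obtain $G$-maps, defined over $\mb{C}$,
$$\psi_j:V(p_{j-1})\otimes L(d\lambda_j)\to V(p_j),$$
such that $\psi_j(-\otimes g_jv_{d\lambda_j})$ maps $\mc{L}(p_{j-1})$ isomorphically onto $\mc{L}(p_j)$.
Let
$$A=\psi_\ell(-\otimes g_\ell v_{d\lambda_\ell})\circ\cdots\circ\psi_1(-\otimes g_1v_{d\lambda_1})\ \in\ \End(V(p_0))\otimes\mc{O}.$$
Then $A$ acts on the line $\mc{L}(p_0)$ by a scalar $s\in\mb{K}^\times$.
This scalar is a root of the characteristic polynomial of $A$, which is monic with coefficients in $\mc{O}$.
Since $\mc{O}$ is integrally closed, $s\in\mc{O}$.

Let $B=HU$.
Replacing each $g_j$ by $gg_jb_j$, with $g\in G$ and $b_j\in B$, conjugates $A$ by $g$ and multiplies it by $\prod_jb_j^{d\lambda_j}$.
So the function
$$(g_1,\dots,g_\ell)\ \longmapsto\ s(gg_1b_1,\dots,gg_\ell b_\ell)\prod_jb_j^{-d\lambda_j}$$
is again a root of the same characteristic polynomial.
There are only finitely many roots in $\mc{O}$, and $G\times B^\ell$ is connected.
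Hence this function is equal to $s$.
By the Borel--Weil theorem, $s$ is a nonzero element of $\big(\bigotimes_jL(d\lambda_j)^*\big)^G$.
The dual space $\big(\bigotimes_jL(d\lambda_j)\big)^G$ is therefore nonzero as well.
\end{proof}

\section{Epilogue} \label{S:epi}

\subsection{Remark on the Bases}
By Lemma \ref{L:lt}, any basis of $\mb{C}[\Conf_{2,1}]$ whose elements have distinct $\g$-vectors is indexed by $\GQ\cap\mb{L}$.
We have not compared our basis with the generic characters of \cite{F1} or \cite{F3}.
Outside Dynkin type we prove the polyhedral model, but we make no claim of a cluster structure.

\subsection{Remark on the Saturation Conjecture}
In simply-laced type one would like to take $d=1$ in Theorem \ref{T:sat}.
Our proof does so whenever $\Phi$ fixes an integral vertex, which is automatic in type $A$.
However, it never uses that $G$ is simply laced, and $d=1$ fails for $\mathrm{Spin}(5)$.
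Indeed, if $\varpi$ is the highest weight of the vector representation, then $\varpi$ is a root and $L(2\varpi)^{\otimes3}$ has an invariant, but $L(\varpi)^{\otimes3}$ has none.
So a further idea is needed for $E_7$ and $E_8$.

\begin{thebibliography}{KLM2}

\bibitem[B]{B} R. Bautista, \emph{The category of morphisms between projective modules}, Comm. Algebra 32 (2004).

\bibitem[BK]{BK} P. Belkale and S. Kumar, \emph{Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups}, J. Algebraic Geom. 19 (2010).

\bibitem[BFZ]{BFZ} A. Berenstein, S. Fomin and A. Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky, \emph{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. 143 (2001).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

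\bibitem[DWZ]{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, \emph{Quivers with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).

\bibitem[DR]{DR} V. Dlab and C. M. Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. 173 (1976).

\bibitem[F1]{F1} J. Fei, \emph{Tensor product multiplicities via upper cluster algebras}, arXiv:1603.02521.

\bibitem[F2]{F2} J. Fei, \emph{Crystal structure of upper cluster algebras}, arXiv:2309.08326.

\bibitem[F3]{F3} J. Fei, \emph{Ramified quivers with potentials, monodromy characters, and cluster bases I}, arXiv:2610.09868.

\bibitem[F4]{F4} J. Fei, \emph{Tensor product multiplicity for affine Lie algebras via Laurent phenomenon algebras}, arXiv:2612.40444.

\bibitem[FZ]{FZ} S. Fomin and A. Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Fr]{Fr} L. Francone, \emph{The minimal monomial lifting of cluster algebras I: branching problems}, arXiv:2310.11808.

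\bibitem[FO]{FO} N. Fujita and H. Oya, \emph{Newton--Okounkov polytopes of Schubert varieties arising from cluster structures}, arXiv:2002.09912.

\bibitem[HS]{HS} J. Hong and L. Shen, \emph{Tensor invariants, saturation problems, and Dynkin automorphisms}, arXiv:1404.4098.

\bibitem[Kan]{Kan} Y. Kanakubo, \emph{Polyhedral realizations for $B(\infty)$ and extended Young diagrams, Young walls of type $A^{(1)}_{n-1}$, $C^{(1)}_{n-1}$, $A^{(2)}_{2n-2}$, $D^{(2)}_n$}, arXiv:2110.14140.

\bibitem[KN]{KN} Y. Kanakubo and T. Nakashima, \emph{Adapted sequence for polyhedral realization of crystal bases}, arXiv:1904.10919.

\bibitem[KLM1]{KLM1} M. Kapovich, B. Leeb and J. Millson, \emph{Polygons in buildings and their refined side lengths}, Geom. Funct. Anal. 19 (2009).

\bibitem[KLM2]{KLM2} M. Kapovich, B. Leeb and J. Millson, \emph{The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra}, Mem. Amer. Math. Soc. 192 (2008).

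\bibitem[KM1]{KM1} M. Kapovich and J. Millson, \emph{A path model for geodesics in Euclidean buildings and its applications to representation theory}, Groups Geom. Dyn. 2 (2008).

\bibitem[KM2]{KM2} M. Kapovich and J. Millson, \emph{Structure of the tensor product semigroup}, Asian J. Math. 10 (2006).

\bibitem[K1]{K1} M. Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993).

\bibitem[K2]{K2} M. Kashiwara, \emph{Global crystal bases of quantum groups}, Duke Math. J. 69 (1993).

\bibitem[K3]{K3} M. Kashiwara, \emph{On crystal bases}, CMS Conf. Proc. 16 (1995).

\bibitem[Kav]{Kav} K. Kaveh, \emph{Crystal bases and Newton--Okounkov bodies}, Duke Math. J. 164 (2015).

\bibitem[KT]{KT} A. Knutson and T. Tao, \emph{The honeycomb model of $GL_n(\mb{C})$ tensor products I}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Ku]{Ku} S. Kumar, \emph{Proof of the Parthasarathy--Ranga Rao--Varadarajan conjecture}, Invent. Math. 93 (1988).

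\bibitem[LS]{LS} D. Labardini-Fragoso and B. Schumann, \emph{Landau--Ginzburg potentials via projective representations}, arXiv:2208.00028.

\bibitem[Li]{Li} P. Littelmann, \emph{A Littlewood--Richardson rule for symmetrizable Kac--Moody algebras}, Invent. Math. 116 (1994).

\bibitem[N]{N} T. Nakashima, \emph{Polyhedral realizations of crystal bases for integrable highest weight modules}, J. Algebra 219 (1999).

\bibitem[NZ]{NZ} T. Nakashima and A. Zelevinsky, \emph{Polyhedral realizations of crystal bases for quantized Kac--Moody algebras}, Adv. Math. 131 (1997).

\bibitem[O]{O} OpenAI, \emph{Tensor saturation for even spin groups}, preprint, September 2026, github.com/openai/math.

\bibitem[PRV]{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, \emph{Representations of complex semi-simple Lie groups and Lie algebras}, Ann. of Math. 85 (1967).

\bibitem[Re]{Re} M. Reineke, \emph{On the coloured graph structure of Lusztig's canonical basis}, Math. Ann. 307 (1997).

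\bibitem[S]{S} S. Sam, \emph{Symmetric quivers, invariant theory, and saturation theorems for the classical groups}, arXiv:1009.3040.

\end{thebibliography}
\end{document}
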